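\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{assum}[thm]{Assumptions}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{On the Schr\"odinger equation outside overlapping strictly convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the semi-classical Schr\"odinger flow satisfies Strichartz estimates without loss on every compact Riemannian manifold with corners whose faces are strictly geodesically concave. The dimension, the codimension of the corners and the angles between the faces are arbitrary. As a consequence, the Euclidean estimates hold globally in time outside a finite union of strictly convex obstacles in $\R^n$, $n\geq3$, which share an interior point and meet transversally. In such domains, small solutions of the mass-critical equation scatter.
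\end{abstract}

\section{Introduction}

Consider a Riemannian manifold $(M,g)$ of dimension $n\geq2$, with the Dirichlet condition if it has a boundary. The Schr\"odinger flow is said to satisfy Strichartz estimates without loss on a time interval $J$ when
\begin{equation}\label{stri}
\|e^{it\Delta_g}u_0\|_{L^q(J,L^r(M))}\leq C\|u_0\|_{L^2(M)}
\end{equation}
for the exponents
\begin{equation}\label{adm}
\frac2q+\frac nr=\frac n2,\qquad q>2.
\end{equation}
In $\R^n$ one may take $J=\R$; see \cite{KT} and its references. On a closed manifold, Burq, G\'erard and Tzvetkov \cite{BGT} obtained \eqref{stri} for data of frequency $1/h$ on intervals of length $h$. For a general smooth boundary even this semi-classical estimate fails, because of whispering gallery modes \cite{Iv2}, and one has estimates with a loss or with fewer exponents \cite{An,BSS1,BSS2}.

Ivanovici \cite{Iv} proved that nothing is lost when the boundary is smooth and strictly geodesically concave, as Smith and Sogge \cite{SS} had done for waves. She deduced \eqref{stri} with $J=\R$ outside a strictly convex obstacle. Her theorem underlies the nonlinear theory in that setting \cite{KVZ}, and it has been extended to certain families of disjoint obstacles \cite{La}. Its proof uses the Melrose--Taylor parametrix, which requires a smooth boundary.

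As soon as two convex obstacles overlap, the boundary has an edge, and more obstacles create corners of higher codimension. A wave may then glance along a face, be reflected several times at every distance from an edge, and be diffracted by that edge while travelling almost parallel to it. The propagation of singularities in this situation was analysed in \cite{Va,MVW}, but no parametrix is known. For domains with corners, the estimates without loss that we know in the literature concern flat faces in the plane: sectors \cite{Fo}, polygons \cite{BFHM} and their exteriors \cite{BMW}. They rely on separation of variables.

In this paper we allow curved faces and corners of every codimension.

\begin{assum}\label{ass1}
$(S,g)$ is a compact Riemannian manifold with corners, of dimension $n\geq2$. Thus each point is the origin of coordinates $(z,x)\in\R^{n-k}\times\R^k$ in which
\[
S=\{x_1\geq0,\dots,x_k\geq0\}
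\]
and in which $g$ extends smoothly; we call $k$ the \emph{depth} of the point. The faces are strictly geodesically concave up to their edges:
\begin{equation}\label{concave}
\Hess x_j(v,v)>0\quad\text{for all }v\neq0\text{ tangent to }\{x_j=0\}\text{ at a point of }S.
\end{equation}
We denote by $\Delta_g$ the Dirichlet Laplacian.
\end{assum}

The main result is the following.

\begin{thm}\label{main}
Under Assumptions \ref{ass1}, let $(q,r)$ satisfy \eqref{adm}, let $\Psi\in C_0^\infty((0,\infty))$ and let $T>0$. There is $C>0$ such that, for all $h\in(0,1]$ and $v_0\in L^2(S)$,
\begin{equation}\label{semi}
\|e^{ith\Delta_g}\Psi(-h^2\Delta_g)v_0\|_{L^q((-T,T),L^r(S))}\leq Ch^{-\frac1q}\|v_0\|_{L^2(S)}.
\end{equation}
\end{thm}

\begin{rmq}
The theorem applies to every dispersing billiard with transversal corners. Examples are a torus with overlapping strictly convex scatterers, and a cavity enclosed by finitely many balls in general position.
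\end{rmq}

On unit time intervals we recover the estimates known for closed manifolds.

\begin{cor}\label{cor}
Under Assumptions \ref{ass1}, for $(q,r)$ as in \eqref{adm} and $J$ bounded,
\[
\|e^{it\Delta_g}u_0\|_{L^q(J,L^r(S))}\leq C\|(1-\Delta_g)^{\frac1{2q}}u_0\|_{L^2(S)}.
\]
\end{cor}

We prove Theorem \ref{main} by removing the faces one at a time, until Ivanovici's theorem applies. Near a corner we cut the solution by functions of the direction $x/|x|$, so that each piece avoids one face. The commutators are singular at the corner. If one estimates them separately at each dyadic distance from the corner, the sum over the distances diverges logarithmically. The key point is a smoothing estimate with half an angular derivative, Proposition \ref{key}, in which all distances are summed without loss. Its classical counterpart is that a ray turns around a corner through a bounded total angle. This is in the spirit of the collision bounds of Burago, Ferleger and Kononenko \cite{BFK}.

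For waves transversal to the corner, the estimate follows from a multiplier which behaves like the angle between the velocity and the radial direction. For waves glancing along the corner, concavity acts as a constant force pointing away from all faces at once. An explicit multiplier along that force reduces this case to the previous one.

Several ideas are borrowed. The passage from smoothing to Strichartz estimates through the Christ--Kiselev argument \cite{CK} is that of \cite{ST,RS}. In free space, the gain of half an angular derivative is due to Hoshiro and Sugimoto \cite{Ho,Su}. Homogeneous cutoffs are controlled by radiation estimates in many-body scattering \cite{Ya}. Blair \cite{Bl} combined multipliers with a dyadic decomposition in the glancing angle at a smooth concave boundary.

We next turn to exterior domains.

\begin{assum}\label{ass2}
$\Omega=\R^n\setminus(\Theta_1\cup\dots\cup\Theta_m)$, $n\geq3$, where the $\Theta_j$ are compact convex sets with smooth boundaries of positive curvature, and have a common interior point. At each point of $\partial\Omega$, the normals to the hypersurfaces $\partial\Theta_j$ through that point are linearly independent. We denote by $\Delta_D$ the Dirichlet Laplacian on $\Omega$.
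\end{assum}

\begin{thm}\label{global}
Under Assumptions \ref{ass2}, for $(q,r)$ as in \eqref{adm},
\[
\|e^{it\Delta_D}u_0\|_{L^q(\R,L^r(\Omega))}\leq C\|u_0\|_{L^2(\Omega)}.
\]
\end{thm}

The common interior point excludes trapped rays, and it is used only to obtain the local smoothing effect. Since no derivative is lost, the $L^2$ theory of the nonlinear equation carries over from $\R^n$.

\begin{thm}\label{nls}
Under Assumptions \ref{ass2}, consider
\[
i\partial_tu+\Delta_Du=\pm|u|^{p-1}u,\qquad u|_{t=0}=u_0\in L^2(\Omega),\qquad u|_{\partial\Omega}=0.
\]
This problem is globally well posed if $1<p<1+\frac4n$. If $p=1+\frac4n$ it is locally well posed, and for $\|u_0\|_{L^2}$ small the solution is global and scatters in $L^2(\Omega)$.
\end{thm}

We do not reach the endpoint $q=2$. Neither do we treat the Neumann condition, faces of vanishing curvature, or obstacles tangent to each other.

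\section{Estimates for the semi-classical equation on a manifold with strictly concave faces}

This section contains the proof of Theorem \ref{main}. We may assume that $q<\infty$ and, by the Sobolev embedding, that $h$ is small. Norms without a subscript are $L^2$ norms.

\subsection{Restriction to a neighborhood of a corner}

Let $L=ih\partial_t+h^2\Delta_g$. We write $H^1_h$ for $H^1_0$ with the norm $\|u\|+\|h\nabla u\|$, and $H_h^{-1}$ for its dual. Given a compact interval $I\subset(0,\infty)$, we say that $u\in L^2(\R,H^1_0)$ has \emph{energy in $I$} if its Fourier transform in time is supported in $\{\tau:-h\tau\in I\}$. We set
\[
\mathcal N(u)=\|u\|_{L^2L^2}+h^{-1}\|Lu\|_{L^2L^2}.
\]
For such $u$, integration by parts gives $\|u\|_{L^2H^1_h}\lesssim\mathcal N(u)$. Suppose that $\Psi=1$ near $I$. We apply Bernstein's inequality in time, Sobolev's inequality in space (note that $n(\frac12-\frac1r)=\frac2q<1$), and then the spectral theorem. This gives
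\begin{equation}\label{offshell}
h^{\frac1q}\|(1-\Psi(-h^2\Delta_g))u\|_{L^qL^r}\lesssim h^{-\frac12}\|(1-\Psi(-h^2\Delta_g))u\|_{L^2H^1_h}\lesssim h^{-\frac12}\|Lu\|_{L^2H^{-1}_h}.
\end{equation}

\begin{dfn}
A point $o$ of a compact manifold with corners is \emph{good} if it has a neighborhood $U$ such that, for every $I$ and all small $h$,
\begin{equation}\label{good}
h^{\frac1q}\|u\|_{L^q(\R,L^r)}\leq C_I\,\mathcal N(u)
\end{equation}
for all $u$ with energy in $I$ and support in $\R\times U$.
\end{dfn}

This property depends only on the germ of the manifold at $o$. Let $v=e^{ith\Delta_g}\Psi(-h^2\Delta_g)v_0$ and let $\eta$ be a smooth cutoff. Choose $\beta\in\mathcal S(\R)$ with $\hat\beta$ compactly supported and $\beta\geq1$ on $[0,1]$. Then $\beta(t)\eta v$ has energy in a fixed interval, and
\begin{equation}\label{testN}
\mathcal N(\beta\eta v)\lesssim\|v_0\|.
\end{equation}
Hence, if $\eta$ is supported near a good point,
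\begin{equation}\label{hom}
h^{\frac1q}\|\eta v\|_{L^q((0,1),L^r)}\lesssim\|v_0\|.
\end{equation}
By a partition of unity, Theorem \ref{main} follows from the next statement.

\begin{prop}\label{allgood}
If the faces through $o$ are strictly concave at $o$, then $o$ is good.
\end{prop}

We argue by induction on the depth $k$ of $o$. Suppose first that $k\leq1$. Identify a neighborhood of $o$ with a subset of $\mathbb T^{n-1}\times[0,1]$ and extend the metric. Multiply it by $e^{C\phi}$, where $\phi$ vanishes near $o$ and has a non-negative inward derivative, which is positive outside a small neighborhood of $o$. For $C$ large the whole boundary becomes strictly concave. The main theorem of \cite{Iv} states that \eqref{semi} holds on a compact manifold with smooth strictly concave boundary (for small $T$, hence for any $T$). We apply it, with Duhamel's formula, to $\Psi(-h^2\Delta_g)u$ on each unit time interval, and we sum using $\ell^2\subset\ell^q$. Together with \eqref{offshell} this proves \eqref{good}.

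From now on $k\geq2$. After a change of variables $z\mapsto z+c(z)x$, the $z$ and $x$ directions are orthogonal on the corner $\{x=0\}$. If $(\zeta,\xi)$ is dual to $(z,x)$, the principal symbol of $-h^2\Delta_g-1$ is
\begin{equation}\label{symbol}
p=G(\xi,\xi)+2B\cdot\xi-T,\qquad G>0,\qquad B|_{x=0}=0.
\end{equation}
Here $G,B,T$ depend on $(x,z,\zeta)$, and $1-T$ is a positive quadratic form in $\zeta$. We denote by $G_0,T_0$ the values at $x=0$, and we set
\[
\alpha=\nabla_xT|_{x=0},\qquad a=G_0\alpha,\qquad |x|_G^2=G_0^{-1}(x,x).
\]
Let $v$ be the vector tangent to the corner which corresponds to $\zeta\neq0$. The formula for the Christoffel symbols and \eqref{concave} give
\begin{equation}\label{force}
a_j=2\Hess x_j(v,v)>0,\qquad j=1,\dots,k.
\end{equation}
The vector $a$ is the force mentioned in the introduction.

Take $c_0>0$ small, so that $a_j\geq3c_0|a|$ near $o$. Choose $\chi_1,\dots,\chi_k\in C^\infty(\R^k\setminus0)$, real and homogeneous of degree zero, with the following properties:
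\begin{itemize}
\item $\sum_j\chi_j=1$ on the closed positive orthant;
\item $x_j\geq c_0|x|$ on $\supp\chi_j$;
\item each $\chi_j$ is constant on $\{x_1\geq2c_0|x|\}$.
\end{itemize}
Fix $j$ and write $\chi=\chi_j$. Let $\Gamma$ be either of the convex cones
\[
\Gamma_0=\{x_i>0\text{ for all }i\},\qquad\Gamma_1=\{x_i>0\text{ for all }i\neq j\},
\]
and let $\Sigma=\Gamma\cap\supp\nabla\chi$. Since $k\geq2$, the cone $\Gamma$ has at least one face. Hence Hardy's inequality $\||x|^{-1}u\|\lesssim\|\nabla_xu\|$ holds on $H^1_0(\Gamma)$, and $-a\notin\overline\Gamma$. As $\chi$ is constant near $a$,
\begin{equation}\label{away}
\text{the directions in $\Sigma$ stay at a positive distance from those of }\pm a.
\end{equation}

Set
\[
\Delta_0=G_0(\nabla_x,\nabla_x),\qquad y=|x|G_0\nabla\chi,\qquad Y=y\cdot\nabla_x,
\]
and let $\|\cdot\|_\Sigma$ be the norm of $L^2(\R^{n-k}\times\Sigma)$. We measure half a derivative along $Y$ by
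\begin{equation}\label{star}
\|u\|_*^2=\inf\sum_{\Lambda=1,2,4,\dots}\Big(\Lambda\||x|^{-1}u_\Lambda\|_\Sigma^2+\Lambda^{-1}\|Yu_\Lambda\|_\Sigma^2+\Lambda^{-1}\|h\nabla_xu_\Lambda\|_\Sigma^2\Big).
\end{equation}
The infimum is over finite decompositions $u=\sum u_\Lambda$ in $H^1_0(\Gamma,L^2_z)$. This is a Hilbertian seminorm. Smooth functions act boundedly on it. Thanks to the last term, so do $h$-pseudo-differential operators of order zero in $z$. The Cauchy--Schwarz and Hardy inequalities give
\begin{equation}\label{trivial}
\||x|^{-1}u\|_\Sigma\lesssim\|u\|_*\lesssim\|\nabla_xu\|.
\end{equation}
Moreover, for $u\in H^1_0(\Gamma_0,L^2_z)$ and $v\in H^1_0(\Gamma_1,L^2_z)$,
\begin{equation}\label{bil}
|\langle[\Delta_0,\chi]u,v\rangle|\lesssim\|u\|_*\|v\|_*.
\end{equation}
Indeed, $[\Delta_0,\chi]=2|x|^{-1}Y+O(|x|^{-2})$ is skew-symmetric and supported in $\supp\nabla\chi$. In the pairing of $u_\Lambda$ with $v_{\Lambda'}$ we let it act on the factor with the smaller index. We gain $\min(\Lambda/\Lambda',\Lambda'/\Lambda)^{1/2}$, and Schur's test applies.

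The rest of the section is mostly devoted to the following smoothing estimate.

\begin{prop}\label{key}
Let $\Gamma$ be $\Gamma_0$ or $\Gamma_1$. If $h$ is small and $u\in H^1_0(\R^{n-k}\times\Gamma)$ is supported in a small fixed neighborhood of $o$, then
\[
h\|u\|_*^2\lesssim\|u\|^2+h^{-2}\|(h^2\Delta_g+1)u\|^2.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{allgood}]
By Plancherel's theorem in time, Proposition \ref{key} gives, in either cone,
\begin{equation}\label{keyt}
h\int_\R\|u(t)\|_*^2\,dt\lesssim\mathcal N(u)^2
\end{equation}
for $u$ supported near $o$ with energy in $I$. Let $S'=\mathbb T^{n-k+1}\times[0,1]^{k-1}$, with a metric chosen so that $S'$ coincides near $o$ with $(\R^{n-k}\times\overline\Gamma_1,g)$. In $S'$ the point $o$ has depth $k-1$, so it is good by induction.

Let $u$ be as in \eqref{good}, on $S$. It is enough to estimate $w=\chi u$. Extended by zero, $w$ belongs to $L^2(\R,H^1_0(S'))$ and has energy in $I$. In the rest of the proof all operators are taken on $S'$. We have $\nabla\chi=O(|x|^{-1})$, while $G-G_0$ and the coefficients of $B$ are $O(|x|)$. Hence Hardy's inequality gives
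\[
Lw=F+h^2[\Delta_0,\chi]u,\qquad\|F\|_{L^2L^2}\lesssim h\,\mathcal N(u).
\]
Moving the commutator onto a test function, we also find
\[
\|h^2[\Delta_0,\chi]u\|_{H^{-1}_h}\lesssim h\||x|^{-1}u\|_\Sigma.
\]
Thus $\|Lw\|_{L^2H_h^{-1}}\lesssim h^{1/2}\mathcal N(u)$, by \eqref{trivial} and \eqref{keyt}. So \eqref{offshell} gives the desired bound for $(1-\Psi(-h^2\Delta_g))w$.

Next, let $\Phi(t)=e^{-ith\Delta_g}\Psi(-h^2\Delta_g)w(t)$. With $v$ as in \eqref{testN},
\[
\langle\Phi(t)-\Phi(s),v_0\rangle=\frac1{ih}\int_s^t\langle Lw,\eta v\rangle\,dt',
\]
where $\eta$ is supported near $o$ and equals one near the support of $u$. We use \eqref{bil}, and we apply \eqref{keyt} in $\Gamma_1$ to $\beta\eta v$ and its time translates. For $s\leq t\leq s+1$ we obtain
\[
\|\Phi(t)-\Phi(s)\|^2\lesssim\int_s^t\big(h^{-2}\|F\|^2+h\|u\|_*^2\big)\,dt'.
\]
Now \eqref{hom} and Lemma \ref{ck} give, on every unit interval $J$,
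\[
h^{\frac2q}\|\eta\Psi(-h^2\Delta_g)w\|^2_{L^q(J,L^r)}\lesssim\int_J\big(\|u\|^2+h^{-2}\|F\|^2+h\|u\|_*^2\big)\,dt.
\]
We sum over $J$ and use \eqref{keyt}. Since $w=\eta w$, the proof is complete.
\end{proof}

\subsection{The model operator. Elliptic and hyperbolic regions}

\subsubsection{Reduction to a model}

Write $D=-ih\nabla_x$, and let $c^w$ be the semi-classical Weyl quantization in $z$ of a symbol $c(x,z,\zeta)$. Such operators preserve the Dirichlet condition. We call \emph{model operator} an operator
\begin{equation}\label{model}
P=\sum_{i,j}D_iG_{ij}^wD_j+\sum_j(B_j^wD_j+D_jB_j^w)-T^w
\end{equation}
whose symbols are real and bounded with all derivatives, with $G\geq c>0$ and $B|_{x=0}=0$. It acts on functions $u\in(H^2\cap H^1_0)(\Gamma,L^2_z)$ supported in $|x|\leq1$. We define $p,\alpha,a,|x|_G,y$ as above, and $\|\cdot\|_*$ by \eqref{star} with $Y=y^w\cdot\nabla_x$. We set
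\[
N(u)=\|u\|+h^{-1}\|Pu\|.
\]
By Lemma \ref{H2}, $\|Du\|+\|D^2u\|\lesssim N(u)$. We shall prove that
\begin{equation}\label{goal}
h\|u\|_*^2\lesssim N(u)^2
\end{equation}
in two cases:
\begin{itemize}
\item \emph{hyperbolic:} $T_0\geq c>0$;
\item \emph{glancing:} $T_0=\vartheta(\zeta_1)$, where $\vartheta$ is smooth, non-decreasing, constant near $\pm\infty$ and equal to the identity near $0$; moreover $a_j\geq c>0$ for all $j$, and \eqref{away} holds uniformly.
\end{itemize}

Let us check that this implies Proposition \ref{key}. Since $\Gamma$ is convex, a function for which the right side there is finite belongs to $H^2$ \cite[Ch.~3]{Gr}. Its semi-classical $H^2$ norm is controlled by that right side. Conjugation by the square root of the density brings $-h^2\Delta_g-1$ to the form \eqref{model}, up to $O(h^2)$, with the symbols in \eqref{symbol}. We split $u$ by a finite partition of unity in $(z,\zeta)$. Commutators with the cutoffs, and changes of order $h$ in the coefficients, only add $O(hN(u))$ to $Pu$.

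The elliptic piece $u_e$ is localized in $T_0\leq-c$. There the form of $P$ is coercive for $|x|$ small. Thus $\|Du_e\|\lesssim hN(u)$, and \eqref{trivial} suffices.

The other pieces are compactly localized in $(z,\zeta)$. Where $T_0\geq c$, we modify the symbols outside the region of localization and obtain the hyperbolic model. If $k=n$, this is the only case. Near a point where $T_0=0$ we have $dT_0\neq0$, so a canonical transformation in $(z,\zeta)$ turns $T_0$ into $\zeta_1$. We conjugate by a unitary Fourier integral operator in $z$ which quantizes it and does not depend on $x$ \cite[Ch.~11, 12]{Zw}. By Egorov's theorem we obtain \eqref{model} with the transformed symbols. The resulting $O(h)$ changes in $Y$ are absorbed by the last term of \eqref{star}. Finally we replace $\zeta_1$ by $\vartheta(\zeta_1)$, and we extend $G$, $B$ and $T-T_0$ by a smooth retraction onto a small neighborhood of the point. By \eqref{force} and \eqref{away}, this is the glancing model.

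\subsubsection{The commutator identity}

Let $m=Z(x,z,\zeta)\cdot\xi$ and $\ell(x,z,\zeta)$ be real, and let $M=\frac12\sum_j(Z_j^wD_j+D_jZ_j^w)$. Integration by parts in $x$ gives the Rellich identity
\begin{equation}\label{rellich}
\frac2h\Im\langle Pu,Mu\rangle+\Re\langle Pu,\ell^wu\rangle=Q(u)+\sum_{j}\Re\int_{\partial\Gamma\cap\{x_j=0\}}\langle G_{jj}^wD_ju,Z_j^wD_ju\rangle_{L^2_z}.
\end{equation}
The sum is over the faces of $\Gamma$, and $Q$ is a form on $\Gamma$ with principal symbol
\[
\{p,m\}_{x,\xi}+\ell p+\{p,m\}_{z,\zeta}.
\]
The last bracket is cubic in $\xi$ and will be an error term. The other two terms are quadratic in $\xi$, and we regard them as a matrix symbol acting on $(u,Du)$. A non-negative real quadratic polynomial has a non-negative matrix. We may therefore bound them below by the sharp G\aa rding inequality for systems \cite[\S18.6]{Hor}.

\subsubsection{Hyperbolic region}

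\begin{prop}\label{hyp}
In the hyperbolic case \eqref{goal} holds for $h\leq h_0$. The constant and $h_0$ depend only on $\chi$, on $c$ and on finitely many bounds for the symbols.
\end{prop}

\begin{proof}
Write $N=N(u)$, $\mathcal E(x)=\|u(x)\|^2_{L^2_z}+\|Du(x)\|^2_{L^2_z}$ and $p_0=G_0(\xi,\xi)-T_0$. The coefficients of $p-p_0$ are $O(|x|)$.

\emph{Step 1: a bound at each scale.} We claim that, for a large constant $C_0$,
\begin{equation}\label{flux}
\mathcal F:=\sup_{R\geq C_0h}\frac1R\int_{|x|\leq R}\mathcal E\,dx\lesssim N^2.
\end{equation}
This is an estimate of Morrey--Campanato type, as in \cite{PV}. Let $C_0h\leq R\leq1$ and $d=(R^2+|x|_G^2)^{1/2}$. We use \eqref{rellich} with $Z=x/d$ and $\ell=-R^2/d^3$. The left side is $O(N^2)$. The boundary terms vanish, because $Z$ is tangent to the faces. Since $(x\cdot\xi)^2\leq|x|_G^2\,G_0(\xi,\xi)$,
\[
\{p_0,m\}_{x,\xi}+\ell p_0\geq R^2d^{-3}\big(G_0(\xi,\xi)+T_0\big).
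\]
The terms coming from $p-p_0$ and from the bracket in $(z,\zeta)$ have bounded coefficients. The remainders of the calculus in $z$ have coefficients $O(h/d)=O(1)$. All of these contribute $O(N^2)$. The terms in which further $x$ derivatives fall on $Z$ or $\ell$ are bounded by
\[
\int hd^{-2}\mathcal E\,dx\lesssim\frac hR\,\mathcal F.
\]
Hence $\mathcal F\lesssim N^2+\mathcal F/C_0$, which proves \eqref{flux}.

\emph{Step 2: summation over the scales.} Let $\varrho=|x|$, $\omega=x/|x|$ and $\nu=\omega\cdot\xi$. Define
\[
b=\frac{x\cdot\xi}{T_0^{1/2}|x|_G}=\frac{\nu}{T_0^{1/2}|\omega|_G},\qquad e=\frac{G_0(\xi,\xi)}{T_0}-b^2\geq0.
\]
On $p_0=0$ these are the cosine and the squared sine of the angle between the velocity and the radial direction. We have
\begin{equation}\label{be}
p_0=T_0(b^2+e-1),\qquad\{p_0,b\}_{x,\xi}=\frac{2T_0^{1/2}e}{|x|_G},\qquad(y\cdot\xi)^2\lesssim e.
\end{equation}
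The last inequality holds because $x\cdot\nabla\chi=0$, so that $y\cdot\xi$ vanishes when $G_0\xi$ is parallel to $x$. Put
\[
\varepsilon=\Big(\frac h\varrho\Big)^{\frac1{16}}+\varrho^{\frac1{16}},\qquad\gamma=\frac{b^2-1}{b^2+1},\qquad W=W(b,\varepsilon)=(\gamma^2+\varepsilon^4)^{\frac14}.
\]
Let $0\leq\kappa\in C_0^\infty(\R)$ equal one on $[-2,2]$, and define
\[
f=\int_0^b\frac{\kappa(b')}{W(b',\varepsilon)}\,db',\qquad\ell=\frac{\gamma}{T_0^{1/2}|x|_GW^3}.
\]
For $h\lesssim\varrho\lesssim1$, the functions $f$ and $\partial_\varepsilon f$ are bounded, and $|\ell|\lesssim(\varrho\varepsilon)^{-1}\lesssim h^{-1}$.

These symbols do not involve the variables dual to $\omega$. After conjugation by $\varrho^{(k-1)/2}$ we quantize them in $(\varrho,z)$, with $\omega$ as a parameter. Choose cutoffs $\beta_R$ supported in $\varrho\simeq R$, with $R$ dyadic and $h\lesssim R\lesssim1$, such that $\sum\beta_R^2=1$ on $[h,1]$. Let
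\[
M=\sum_R\beta_Rf^w\beta_R,\qquad M'=\sum_R\beta_R\ell^w\beta_R.
\]
Both operators preserve the Dirichlet condition, $\|M\|\lesssim1$ and $\|M'\|\lesssim h^{-1}$. Therefore
\[
Q(u):=\frac2h\Im\langle Pu,Mu\rangle+\Re\langle Pu,M'u\rangle=O(N^2).
\]
After one integration by parts, which gives no boundary term, $Q$ is a form in $(u,Du)$.

On the shell $\varrho\simeq R$ we have $\varepsilon\simeq\varepsilon_R$. There each of $\partial_z,\partial_\zeta,\partial_\nu,\partial_\omega,\varrho\partial_\varrho$ costs at most $\varepsilon_R^{-2}$. After rescaling we are thus in the standard calculus, with parameter $h/(R\varepsilon_R^4)\lesssim\varepsilon_R^{12}$. We call a form \emph{negligible} if it is bounded by a multiple of
\[
\sum_R\frac{\varepsilon_R}R\int_{\varrho\simeq R}\mathcal E\,dx.
\]
This sum is $O(N^2)$, by \eqref{flux} and because $\sum_R\varepsilon_R\lesssim1$.

The following parts of $Q$ are negligible.
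\begin{itemize}
\item The terms coming from $p-p_0$ or from brackets in $(z,\zeta)$, and the remainders of the calculus and of G\aa rding's inequality. Their coefficients are $O\big(R^{-1}(R+h/R)\varepsilon_R^{-8}\big)$, and $R+h/R\lesssim\varepsilon_R^{16}$.
\item The term in which $\varepsilon$ is differentiated, since $|\partial_\varepsilon f\,\partial_\varrho\varepsilon|\lesssim\varepsilon/\varrho$.
\item The term in which $\sum\beta_R^2$ is differentiated, since it is supported where $\varepsilon\simeq1$.
\end{itemize}
By \eqref{be}, what remains has the symbol $\sum\beta_R^2$ times
\[
\frac{T_0^{1/2}}{|x|_G}\left[\Big(\frac{2\kappa(b)}W+\frac\gamma{W^3}\Big)e+(1+b^2)\frac{\gamma^2}{W^3}\right].
\]
The coefficient of $e$ is at least $c/W$. For $|b|\leq2$ this follows from $|\gamma|\leq W^2$, and for $|b|\geq2$ from $\gamma\geq3/5$. Also $\gamma^2/W^3=W-\varepsilon^4/W^3\geq W-\varepsilon$. Since $1+b^2+e\simeq\langle\xi\rangle^2$ and $W\lesssim1$, the last display is bounded below by
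\begin{equation}\label{lower}
\frac c\varrho\Big(W\langle\xi\rangle^2+\frac{(y\cdot\xi)^2}W\Big)-\frac{C\varepsilon}\varrho\langle\xi\rangle^2.
\end{equation}

Take a dyadic partition of unity $\sum_\sigma\varphi(W/\sigma)=1$, and set
\[
u_{R,\sigma}=\beta_R\,\varphi(W/\sigma)^w\beta_Ru,\qquad\varepsilon_R\lesssim\sigma\lesssim1.
\]
Up to negligible terms, the sum in \eqref{pieces} below is a form whose symbol is dominated by $\sum\beta_R^2$ times the first term of \eqref{lower}. G\aa rding's inequality therefore gives
\begin{equation}\label{pieces}
\sum_{R,\sigma}\frac1R\Big(\sigma\|u_{R,\sigma}\|^2+\sigma\|Du_{R,\sigma}\|^2+\sigma^{-1}\|hYu_{R,\sigma}\|^2\Big)\lesssim N^2.
\end{equation}
Assign $u_{R,\sigma}$ to the index $\Lambda\simeq\sigma R/h\gtrsim1$. The pieces with a given index have supports of bounded overlap. Moreover
\[
h\Lambda R^{-2}\simeq\sigma/R,\qquad h\Lambda^{-1}\simeq h^2/(\sigma R)\lesssim\sigma/R.
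\]
Thus \eqref{pieces} bounds $h\|\sum u_{R,\sigma}\|_*^2$. The remainder $(1-\sum\beta_R^2)u$ is supported in $|x|\leq h$, and it is bounded by \eqref{trivial} and \eqref{flux}.
\end{proof}

\subsection{Glancing region}

We now prove \eqref{goal} in the glancing case. Write $E=T_0=\vartheta(\zeta_1)$ and $N=N(u)$.

\subsubsection{Preliminaries}

For a large constant $K$, set
\[
\mu_0=(E^2+K^2h^{4/3})^{\frac12},\qquad\mu=(\mu_0^2+|x|^2)^{\frac12}.
\]
We use the same letters for the corresponding Fourier multipliers in $z$. Note that $h\mu^{-3/2}\leq K^{-3/2}$. Let $S^s$ be the class of symbols with
\[
|\partial_z^{\beta'}\partial_{x,\zeta}^\beta c|\lesssim\mu^{s-|\beta|}.
\]
For fixed $x$ these classes have the usual calculus \cite[Ch.~18]{Hor}, uniformly in $x$ and $K$, and each further term in an expansion gains $h/\mu$.

If $c\in S^s$, we say that $c\,\xi^\beta$ has \emph{weight} $s+|\beta|/2$. Then $p$ has weight $1$. A bracket in $(z,\zeta)$ lowers the weight by $1$, and a bracket in $(x,\xi)$ lowers it by $3/2$. We have
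\[
p=p_0+p_1,\qquad p_0=G_0(\xi,\xi)-s,\qquad s=E+\alpha\cdot x,
\]
where the terms of $p_1$ have weight at least $3/2$.

We shall use the weighted elliptic estimate
\begin{equation}\label{wH2}
\|\mu^{-1/2}Du\|+\|\mu^{-1}D^2u\|\lesssim N.
\end{equation}
To prove it, apply Lemma \ref{H2} to $\mu^{-1}u$ and commute $\mu^{-1}$ through the operator. Since $\mu^{-1}T^w$ and $\mu^{-1}B^w$ are bounded, we obtain
\[
\|\mu^{-1}D^2u\|\lesssim N+\|\mu^{-1/2}Du\|+h^{1/3}\|\mu^{-1}D^2u\|.
\]
An integration by parts gives $\|\mu^{-1/2}Du\|^2\lesssim\|\mu^{-1}D^2u\|\|u\|+\|u\|^2$, and \eqref{wH2} follows. In particular, a form of non-negative weight and of degree at most three in $\xi$ is $O(N^2)$.

\subsubsection{A multiplier along the force}

\begin{lemma}\label{stark}
If $K$ is large and $h$ is small, then
\[
\|\mu_0\mu^{-5/4}u\|+\|\mu_0\mu^{-7/4}Du\|+\|\mu^{-1/4}u\|_\Sigma+\|\mu^{-3/4}Du\|_\Sigma\lesssim N.
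\]
\end{lemma}

\begin{proof}
Let $A=G_0(\alpha,\alpha)^{1/2}\simeq1$, and define $\delta,\sigma>0$ by
\[
\delta^2=\mu_0^2+A^2|x|_G^2-(\alpha\cdot x)^2,\qquad\sigma^2=s^2+\delta^2.
\]
Then $\sigma\simeq\mu$ and $\sigma\in S^1$. We have $\delta\geq\mu_0$ everywhere, and $\delta\gtrsim\mu$ on $\Sigma$ by \eqref{away}. We use \eqref{rellich} with
\[
Z=\sigma^{-1/2}a,\qquad\ell=A^2\sigma^{-3/2}.
\]
The symbol $m$ has weight $0$ and $|\ell|\lesssim h^{-1}$, so the left side is $O(N^2)$. The boundary terms are non-negative for small $h$, because $G_{jj}Z_j$ is a positive elliptic element of $S^{-1/2}$. This is where the concavity of the faces is used.

We turn to the errors in $Q$. The symbols $\{p,m\}_{z,\zeta}$, $\{p_1,m\}_{x,\xi}$ and $\ell p_1$ have non-negative weight. The main symbol $\{p_0,m\}_{x,\xi}+\ell p_0$ has weight $-1/2$. The remainders of the calculus in $z$, and of G\aa rding's inequality, are therefore of size $h\mu^{-3/2}\leq1$. All these terms are $O(N^2)$.

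There remain the terms in which further $x$ derivatives fall on the coefficients. Those with two more derivatives are $O(h^2\|\mu^{-7/4}u\|^2)$. Each derivative carries a factor $h/i$ and the symbols are real. So, up to $O(N^2)$, the terms with one more derivative have the form
\[
h\Re\langle ic^wD_ju,u\rangle=-\tfrac12h^2\langle(\partial_{x_j}c)^wu,u\rangle,\qquad c\in S^{-5/2}\text{ real},
\]
and they obey the same bound. Finally
\begin{equation}\label{absorb}
h^2\mu^{-7/2}\leq K^{-3}\mu_0^2\mu^{-5/2}.
\end{equation}

To compute the main symbol at a given $(z,\zeta)$, choose linear coordinates $x=(x_1,x')$ in which $G_0$ is the identity and $\alpha=a=(A,0)$. Then $s=E+Ax_1$, $\delta^2=\mu_0^2+A^2|x'|^2$ and $m=A\sigma^{-1/2}\xi_1$. We find
\[
\{p_0,m\}_{x,\xi}=A^2\sigma^{-5/2}\big(\sigma^2-s\xi_1^2-A\xi_1\,x'\cdot\xi'\big),
\]
and so
\[
\{p_0,m\}_{x,\xi}+\ell p_0=A^2\sigma^{-5/2}\Big(\sigma(\sigma-s)+(\sigma-s)\xi_1^2+\sigma|\xi'|^2-A\xi_1\,x'\cdot\xi'\Big).
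\]
Now $A^2|x'|^2\leq\delta^2=(\sigma+s)(\sigma-s)\leq2\sigma(\sigma-s)$. The last term in the parenthesis is therefore at most $2^{-1/2}$ times the sum of the two before it. Hence
\[
\{p_0,m\}_{x,\xi}+\ell p_0\gtrsim\delta^2\mu^{-5/2}\big(1+|\xi|^2/\mu\big).
\]
We apply G\aa rding's inequality for each $x$, and we choose $K$ so large that \eqref{absorb} can be absorbed.
\end{proof}

\subsubsection{Reduction to the hyperbolic case}

Fix $K$ large. Take a dyadic partition of unity $1=\sum_l\psi_l(E)$, with $\mu_0\simeq\theta_l^2$ on $\supp\psi_l$. One piece covers $|E|\lesssim Kh^{2/3}$. On each of the others, either $E\simeq\theta_l^2$ or $E\simeq-\theta_l^2$. Let $\phi\in C_0^\infty(\R^k)$ equal one near $0$ and have small support. We write
\[
w_l=\phi(x/\theta_l^2)\psi_l(E)u,\qquad u=u_{\rm out}+\sum_lw_l.
\]

\emph{The outer part.} The function $u_{\rm out}$ is the image of $u$ under a Fourier multiplier in $S^0$, supported where $\mu\simeq|x|$. Cut it into pieces $u_R$ supported in $|x|\simeq R\gtrsim h^{2/3}$. Assign $u_R$ to the index $\Lambda\simeq R^{3/2}/h$. By Lemma \ref{stark},
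\[
h\|u_{\rm out}\|_*^2\lesssim\sum_R\Big(R^{-\frac12}\|u_R\|_\Sigma^2+R^{-\frac32}\|Du_R\|_\Sigma^2\Big)\lesssim\|\mu^{-1/4}u\|^2_\Sigma+\|\mu^{-3/4}Du\|_\Sigma^2\lesssim N^2.
\]

\emph{The inner parts.} Let $n_l=\|\psi_lu\|+\theta_l^{-1}\|D\psi_lu\|$, the norms being taken over $|x|\leq\theta_l^2$. The first two terms in Lemma \ref{stark} give
\[
\sum_l\theta_l^{-1}n_l^2\lesssim N^2.
\]
The commutator of $P$ with $\phi(x/\theta_l^2)$ contributes $O(h\theta_l^{-1}n_l)$ to $Pw_l$. The operator $\phi(x/\theta_l^2)[P,\psi_l]$ is $h$ times an operator of weight $0$ and degree two, so it contributes $O(hN)$ by \eqref{wH2}. It follows that
\begin{equation}\label{Nl}
N_l:=n_l+\frac{\theta_l}h\|Pw_l\|\lesssim n_l+\theta_lN,\qquad\text{and}\qquad\sum_l\theta_l^{-1}N_l^2\lesssim N^2.
\end{equation}

Let $h_l=h/\theta_l^3\lesssim K^{-3/2}$. Denote by $\|\cdot\|_{*,l}$ the seminorm \eqref{star} with $h_l\nabla_x$ in place of $h\nabla_x$. We claim that
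\begin{equation}\label{each}
h\|w_l\|_{*,l}^2\lesssim\theta_l^{-1}N_l^2.
\end{equation}
For the central piece $h_l\simeq1$, and \eqref{each} follows from \eqref{trivial}. If $E\simeq-\theta_l^2$, then $\|Dw_l\|^2+\theta_l^2\|w_l\|^2\lesssim\Re\langle Pw_l,w_l\rangle$, because $\phi$ has small support. Thus $\|Dw_l\|\lesssim h_l\theta_lN_l$, and \eqref{trivial} applies again.

Suppose now that $E\simeq\theta_l^2$. Change $E$ outside $\supp\psi_l$ so that $E\simeq\theta_l^2$ everywhere; this does not affect $Pw_l$. Set $x=\theta_l^2\tilde x$ and $\zeta=\theta_l^3\tilde\zeta$. Then $\theta_l^{-2}P$ becomes a model operator with parameter $h_l$ and symbols
\[
G,\qquad\theta_l^{-1}B,\qquad\theta_l^{-2}T.
\]
On $|\tilde x|\leq1$ these are bounded with all derivatives, uniformly in $l$, and the operator is hyperbolic. Under the unitary rescaling, the seminorm $\|\cdot\|_{*,l}$ equals $\theta_l^{-2}$ times the seminorm of the new model. Proposition \ref{hyp} gives
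\[
h_l\theta_l^4\|w_l\|_{*,l}^2\lesssim N_l^2,
\]
which is \eqref{each}.

It remains to add the pieces. Take nearly optimal decompositions $w_l=\sum_\Lambda w_{l,\Lambda}$, and slightly wider cutoffs $\tilde\psi_l$ with $\tilde\psi_l\psi_l=\psi_l$. Then $\sum_lw_l=\sum_\Lambda w_\Lambda$, where $w_\Lambda=\sum_l\tilde\psi_l(E)w_{l,\Lambda}$. The $\tilde\psi_l$ have bounded overlap, and they commute with $|x|^{-1}$ and $\nabla_x$. For the derivative $Y$ we have
\[
\|[Y,\tilde\psi_l]w\|_\Sigma\lesssim h\theta_l^{-2}\|\nabla_xw\|_\Sigma=\theta_l\|h_l\nabla_xw\|_\Sigma,\qquad\sum_l\theta_l^2\lesssim1.
\]
Therefore, by \eqref{Nl} and \eqref{each},
\[
h\Big\|\sum_lw_l\Big\|_*^2\lesssim\sum_lh\|w_l\|_{*,l}^2\lesssim N^2.
\]
This proves \eqref{goal} in the glancing case, and with it Proposition \ref{key} and Theorem \ref{main}.

\section{Strichartz estimates for the classical equation outside overlapping obstacles}

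To sum over frequencies we use the Littlewood--Paley inequality in the time variable. If $2\leq q,r<\infty$ and the functions $u_\lambda$, with $\lambda$ dyadic, have time frequencies $|\tau|\simeq\lambda^2$, then
\begin{equation}\label{LP}
\Big\|\sum_\lambda u_\lambda\Big\|_{L^qL^r}^2\lesssim\sum_\lambda\|u_\lambda\|_{L^qL^r}^2.
\end{equation}
Let $u_0=\sum_{\lambda\geq1}f_\lambda$ be a dyadic spectral decomposition, in which $f_1$ contains the low frequencies.

\begin{proof}[Proof of Corollary \ref{cor}]
We apply Theorem \ref{main} on intervals of length $1/\lambda$ and sum the $q$-th powers. With $\beta$ as in \eqref{testN}, this gives
\[
\|\beta(t)e^{it\Delta_g}f_\lambda\|_{L^q(\R,L^r(S))}\lesssim\lambda^{1/q}\|f_\lambda\|.
\]
We conclude by \eqref{LP} for large $\lambda$, and by the Sobolev embedding for the other terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
By \eqref{LP} it is enough to estimate $u=e^{it\Delta_D}f_\lambda$, uniformly in $\lambda$. Put the origin at a common interior point of the obstacles. By convexity, $x\cdot\mathbf n\geq0$ on $\partial\Omega$, where $\mathbf n$ is the normal pointing into $\Omega$. Since $\Omega$ is locally diffeomorphic to a convex set, $u(t)\in H^2(\Omega)$. This justifies Morawetz's identity with $\varphi=\langle x\rangle$:
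\[
\frac d{dt}\,2\Im\int_\Omega\bar u\,\nabla\varphi\cdot\nabla u=\int_\Omega\big(4\varphi''(\nabla u,\nabla\bar u)-\Delta^2\varphi\,|u|^2\big)+2\int_{\partial\Omega}\partial_{\mathbf n}\varphi\,|\partial_{\mathbf n}u|^2.
\]
For $n\geq3$ we have $\varphi''\geq\langle x\rangle^{-3}$ and $-\Delta^2\varphi\geq\langle x\rangle^{-7}$. So, for every ball $\mathcal B$,
\[
\|u\|^2_{L^2(\R,H^1(\Omega\cap\mathcal B))}\lesssim\lambda\|f_\lambda\|^2.
\]
For $\lambda>1$ we take the Fourier transform in time and pair the equation with $\eta^2\hat u$, where $\eta$ is a cutoff. This bounds $\lambda\|\eta u\|_{L^2L^2}$ by the local $H^1$ norm. We obtain the smoothing effect
\begin{equation}\label{smoothing}
\lambda^{\frac12}\|u\|_{L^2(\R\times(\Omega\cap\mathcal B))}+\lambda^{-\frac12}\|\nabla u\|_{L^2(\R\times(\Omega\cap\mathcal B))}\lesssim\|f_\lambda\|.
\end{equation}

Let $\eta\in C_0^\infty(\R^n)$ equal one near the obstacles. By transversality, $\overline\Omega$ is a manifold with corners, and its faces are strictly concave. All its points are good, by Proposition \ref{allgood}. We use a partition of unity and rescale time in \eqref{good}, with $h=1/\lambda$. For large $\lambda$ we get
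\[
\|\eta u\|_{L^q(\R,L^r)}\lesssim\lambda^{\frac12}\|\eta u\|_{L^2L^2}+\lambda^{-\frac12}\|[\Delta,\eta]u\|_{L^2L^2}\lesssim\|f_\lambda\|.
\]
For bounded $\lambda$ the same bound holds, because $\eta u$ is bounded in $L^2H^1\cap L^\infty H^1$.

The function $(1-\eta)u$ solves the equation in $\R^n$ with the compactly supported source $-[\Delta,\eta]u$. By \eqref{smoothing}, this source is $O(\lambda^{1/2}\|f_\lambda\|)$ in $L^2L^2$ and $O(\lambda^{-1/2}\|f_\lambda\|)$ in $L^2H^{-1}$. It is therefore $O(\|f_\lambda\|)$ in $L^2H^{-1/2}$. As in \cite{ST}, the dual of the free smoothing effect, the free Strichartz estimates and Lemma \ref{ck} give $\|(1-\eta)u\|_{L^qL^r}\lesssim\|f_\lambda\|$.
\end{proof}

\subsection{Applications}

We prove Theorem \ref{nls}. Theorem \ref{global}, its dual and the Christ--Kiselev lemma \cite{CK} give
\[
\Big\|\int_0^te^{i(t-s)\Delta_D}F(s)\,ds\Big\|_{L^qL^r\cap L^\infty L^2}\lesssim\|F\|_{L^{q'}L^{r'}}.
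\]
Take $r=p+1$ and $q=\frac{4(p+1)}{n(p-1)}>2$. H\"older's inequality gives
\[
\||u|^{p-1}u\|_{L^{q'}(J,L^{r'})}\leq|J|^{1-\frac{n(p-1)}4}\|u\|^p_{L^q(J,L^r)},
\]
and the analogous bound for differences. The usual contraction in $C(J,L^2)\cap L^q(J,L^r)$ applies \cite[Ch.~4]{Ca}. If $p<1+\frac4n$, the existence time depends only on the mass, which is conserved. If $p=1+\frac4n$, the contraction works on any interval on which the linear solution is small in $L^qL^r$. For small data this interval is $\R$. The Duhamel integral then converges in $L^2$ as $t\to\pm\infty$, which is scattering.

\section{Appendix}

\subsection{Second derivatives in a convex cone}

\begin{lemma}\label{H2}
Let $G$ and $u$ be as in \eqref{model}. For small $h$,
\[
\|D^2u\|\lesssim\Big\|\sum_{i,j}D_iG_{ij}^wD_ju\Big\|+h\|Du\|.
\]
\end{lemma}

\begin{proof}
On a convex domain one has $\|\nabla^2u\|\leq\|\Delta u\|$ for $u\in H^2\cap H^1_0$ \cite[Ch.~3]{Gr}. A linear change of variables preserves convexity, so the lemma holds for constant $G$.

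In general, take a partition $\sum_\iota\varphi_\iota^2=1$ of the $(x,z,\zeta)$ space into cells of a small fixed size. Apply the constant case to each $\varphi_\iota^wu$, with $G$ frozen at the center of the cell, and sum the squares. Freezing costs a small multiple of $\|D^2u\|$. The commutators cost $O(h\|D^2u\|+h\|Du\|+h^2\|u\|)$. Finally, $h\|u\|\lesssim\|Du\|$ by Hardy's inequality.
\end{proof}

\subsection{A form of the Christ--Kiselev lemma}

\begin{lemma}\label{ck}
Let $2<q<\infty$, and let $U(t)$ be linear operators such that $\|U(t)f\|_{L^q(J,L^r)}\leq A\|f\|$. Let $\Phi:J\to L^2$ satisfy $\|\Phi(t)-\Phi(s)\|^2\leq\int_s^t\omega$ for $s\leq t$, where $0\leq\omega\in L^1(J)$. Then
\[
\|U(t)\Phi(t)\|_{L^q(J,L^r)}\leq C_qA\Big(\inf_J\|\Phi\|+\|\omega\|_{L^1(J)}^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
By successive bisection, divide $J$ into $2^j$ intervals on which $\omega$ has equal integrals. Let $\Phi_j$ be the step function which agrees with $\Phi$ at one point of each interval. Then $\Phi_j\to\Phi$ uniformly. The difference $\Phi_j-\Phi_{j-1}$ takes $2^j$ values, each of norm $O(2^{-j/2}\|\omega\|_{L^1}^{1/2})$. Hence
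\[
\|U(t)(\Phi_j-\Phi_{j-1})(t)\|_{L^q(J,L^r)}\lesssim A\,2^{j(\frac1q-\frac12)}\|\omega\|_{L^1}^{1/2}.
\]
These bounds are summable because $q>2$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{An} R. Anton, Strichartz inequalities for Lipschitz metrics on manifolds and nonlinear Schr\"odinger equation on domains, \emph{Bull. Soc. Math. France} 136 (2008).

\bibitem{BMW} D. Baskin, J. Marzuola, J. Wunsch, Strichartz estimates on exterior polygonal domains, arXiv:1211.1211.

\bibitem{Bl} M. Blair, Strichartz and localized energy estimates for the wave equation in strictly concave domains, \emph{Amer. J. Math.} 139 (2017).

\bibitem{BFHM} M. Blair, G. A. Ford, S. Herr, J. Marzuola, Strichartz estimates for the Schr\"odinger equation on polygonal domains, \emph{J. Geom. Anal.} 22 (2012).

\bibitem{BSS1} M. Blair, H. Smith, C. Sogge, On Strichartz estimates for Schr\"odinger operators in compact manifolds with boundary, \emph{Proc. Amer. Math. Soc.} 136 (2008).

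\bibitem{BSS2} M. Blair, H. Smith, C. Sogge, Strichartz estimates and the nonlinear Schr\"odinger equation on manifolds with boundary, \emph{Math. Ann.} 354 (2012).

\bibitem{BFK} D. Burago, S. Ferleger, A. Kononenko, Uniform estimates on the number of collisions in semi-dispersing billiards, \emph{Ann. of Math.} 147 (1998).

\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, \emph{Amer. J. Math.} 126 (2004).

\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, 2003.

\bibitem{CK} M. Christ, A. Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} 179 (2001).

\bibitem{Fo} G. A. Ford, The fundamental solution and Strichartz estimates for the Schr\"odinger equation on flat Euclidean cones, \emph{Comm. Math. Phys.} 299 (2010).

\bibitem{Gr} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, 1985.

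\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{Ho} T. Hoshiro, On weighted $L^2$ estimates of solutions to wave equations, \emph{J. Anal. Math.} 72 (1997).

\bibitem{Iv} O. Ivanovici, On the Schr\"odinger equation outside strictly convex obstacles, \emph{Anal. PDE} 3 (2010); arXiv:0809.1060.

\bibitem{Iv2} O. Ivanovici, Counterexamples to Strichartz estimates for the wave equation in domains, \emph{Math. Ann.} 347 (2010).

\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).

\bibitem{KVZ} R. Killip, M. Visan, X. Zhang, Quintic NLS in the exterior of a strictly convex obstacle, \emph{Amer. J. Math.} 138 (2016).

\bibitem{La} D. Lafontaine, Strichartz estimates without loss outside many strictly convex obstacles, preprint, 2018.

\bibitem{MVW} R. Melrose, A. Vasy, J. Wunsch, Diffraction of singularities for the wave equation on manifolds with corners, \emph{Ast\'erisque} 351 (2013).

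\bibitem{PV} B. Perthame, L. Vega, Morrey--Campanato estimates for Helmholtz equations, \emph{J. Funct. Anal.} 164 (1999).

\bibitem{RS} I. Rodnianski, W. Schlag, Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials, \emph{Invent. Math.} 155 (2004).

\bibitem{SS} H. Smith, C. Sogge, On the critical semilinear wave equation outside convex obstacles, \emph{J. Amer. Math. Soc.} 8 (1995).

\bibitem{ST} G. Staffilani, D. Tataru, Strichartz estimates for a Schr\"odinger operator with nonsmooth coefficients, \emph{Comm. Partial Differential Equations} 27 (2002).

\bibitem{Su} M. Sugimoto, Global smoothing properties of generalized Schr\"odinger equations, \emph{J. Anal. Math.} 76 (1998).

\bibitem{Va} A. Vasy, Propagation of singularities for the wave equation on manifolds with corners, \emph{Ann. of Math.} 168 (2008).

\bibitem{Ya} D. Yafaev, Radiation conditions and scattering theory for $N$-particle Hamiltonians, \emph{Comm. Math. Phys.} 154 (1993).

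\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
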